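# The large surface tension limit of a planar drop: arbitrary times, the sharp threshold, and the Craik–Leibovich equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional free boundary Euler equations with general vorticity as the surface tension $k$ tends to infinity. We allow surface waves with velocities of order $k^{1/4}$, and prove that the solution exists on any prescribed time interval once $k$ is large. If the wave energy is $o(k^{1/2})$, the particle trajectories converge to those of the Euler flow in the fixed disc. This threshold is sharp. At wave energy of order $k^{1/2}$ the limit is the Craik–Leibovich equation, with an explicit Stokes drift, coupled to an equation for the wave amplitudes. The error is $O(k^{-1/4})$. At fixed surface tension, the result says that waves of size $\varepsilon$ carrying arbitrary smooth vorticity of size $\varepsilon^2$ have a lifespan $T_\varepsilon$ with $\varepsilon^2T_\varepsilon\to\infty$.

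## 1. Introduction

A simply connected drop $\Omega_t\subset\mathbb R^2=\mathbb C$ with velocity $u$, pressure $\mathcal P$ and surface tension $k$ satisfies
$$
u_t+u\cdot\nabla u+\nabla\mathcal P=0,\quad \operatorname{div}u=0\quad\text{in }\Omega_t,\qquad \mathcal P=k\kappa\quad\text{on }\partial\Omega_t .\tag{1.1}
$$
Here $\kappa$ is the curvature, and $\partial\Omega_t$ moves with normal speed $u\cdot\mathbf n$. Smooth data generate a unique smooth solution for a short time [CS, SZ]. After a scaling and a Galilean transformation we may impose the conserved conditions
$$
|\Omega_t|=\pi,\qquad \int_{\Omega_t}x\,dx=0,\qquad\int_{\Omega_t}u\,dx=0. \tag{1.2}
$$
Let $\omega=\operatorname{curl}u$ and $x^\perp=ix$. Write $u=\nabla\phi+\nabla^\perp\psi$, where $\Delta\psi=\omega$ and $\psi|_{\partial\Omega_t}=0$. The *wave energy* is
$$
\mathcal W_k(t)=\tfrac12\int_{\Omega_t}|\nabla\phi|^2+k\,(|\partial\Omega_t|-2\pi).
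$$

### 1.1 Previous results

Disconzi and Ebin [DE1] asked when large surface tension allows one to neglect the motion of the boundary. They proved convergence to the Euler flow in the unit disc $\mathbb D$ on a short time interval, when $\Omega_0=\mathbb D$ and $\nabla\phi(0)=0$. The best result I know is their later theorem [DE2], which also covers three dimensions. It assumes a round initial domain and $\nabla\phi(0)=O(k^{-1/2})$, hence $\mathcal W_k(0)=O(k^{-1})$. It again requires a short time interval.

After rescaling, the question concerns the lifespan of small solutions. Local theory gives a lifespan $\varepsilon^{-1}$ for data of size $\varepsilon$. For two-dimensional water waves, lifespans $\varepsilon^{-2}$ or longer are known for irrotational flow (see [IT1] for capillary waves), for constant vorticity [IT2, BMM], and for special pairs of point vortices [Su, PV1, PV2]. For general vorticity, Ginsberg and Pusateri [GP] prove long-time existence for three-dimensional gravity waves using dispersive decay, which a drop does not have. I know of no $\varepsilon^{-2}$ result for general vorticity in two dimensions. Bounds uniform in time are false for drops, even for small data [Hu].

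Craik and Leibovich [CL] predicted that waves of size $\varepsilon$ act on a current of size $\varepsilon^2$ by transporting its vorticity with their Stokes drift. The derivations known to me, including the recent two-way coupled models [M1, M2], are formal. The rigorous theory with vorticity in [CaL] concerns the shallow water regime.

### 1.2 Results

Write $\|\cdot\|_s$ and $|\cdot|_s$ for the norms of $H^s(\mathbb D)$ and $H^s(\mathbb T)$, where $\mathbb T=\{e^{i\alpha}\}$. We identify a sequence $(A_n)_{|n|\ge2}$ with the function $\sum A_ne^{in\alpha}$. Let $Z(t,\cdot):\mathbb D\to\Omega_t$ be the Riemann map with $Z(t,0)=0$ and $Z'(t,0)>0$. Fix an integer $m\ge50$ and put
$$
\mathcal N_k(t)=k^{1/4}|Z-z|_{m+1}+k^{-1/4}\|u\circ Z\|_m+\|\omega\circ Z\|_m .
$$
With $\lambda_n=\sqrt{|n|^3-|n|}$, define the wave amplitudes
$$
A^k_n(t)=k^{1/4}e^{i\sqrt k\lambda_nt}\,\frac1{2\pi}\int_{\mathbb T}\Big(|Z|-1+\frac{i\,(u\cdot\mathbf n)\circ Z}{\sqrt k\,\lambda_n}\Big)e^{-in\alpha}\,d\alpha,\qquad |n|\ge2 .
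$$
To first order the boundary is $r=1+k^{-1/4}\operatorname{Re}\sum A_n^ke^{i(n\alpha-\sqrt k\lambda_nt)}$.

The *averaged system*, for a vorticity $\varpi$ on $\mathbb D$ and amplitudes $A$, is
$$
\partial_t\varpi+\big(v[\varpi]+u_S[A]\big)\cdot\nabla\varpi=0,\tag{1.3}
$$
$$
i\,\partial_tA_n=\Big(\beta_n[\varpi]+\sum_j\nu_{nj}|A_j|^2\Big)A_n+\mathcal X_n(A).\tag{1.4}
$$
Here $v[\varpi]=\nabla^\perp\Delta^{-1}\varpi$ with Dirichlet conditions, and
$$
u_S[A]=\sum_{n\ge2}(n-1)\lambda_n\big(|A_n|^2-|A_{-n}|^2\big)|x|^{2n-4}x^\perp,\qquad
\beta_n[\varpi]=\frac n{2\pi}\int_{\mathbb D}\varpi\,\big(1-|x|^{2|n|-2}\big)\,dx .
$$
Equation (1.3) is the Craik–Leibovich equation in vorticity form, with Stokes drift $u_S$.

The real constants $\nu_{nj}$ and the cubic term $\mathcal X$ are the normal form coefficients of the irrotational drop, defined in (5.3). The term $\mathcal X$ couples only *exceptional quartets*. These are the integer solutions, with all $|n_i|\ge2$, of
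$$
n_4=n_1+n_2+n_3,\qquad \lambda_{n_4}=\lambda_{n_1}+\lambda_{n_2}+\lambda_{n_3}.\tag{1.5}
$$
I do not know whether (1.5) has any solution. The results below hold in either case.

**Theorem 1.**

(a) *For data in $H^m(\mathbb D)\times H^{m+1}(\mathbb T)$, the system (1.3)–(1.4) has a unique global solution that is locally bounded in time in this space.*

(b) *For all $M,T>0$ there are $k_0$ and $C$ with the following property. Let $k\ge k_0$, and take smooth data satisfying (1.2) and $\mathcal N_k(0)\le M$. Then the smooth solution of (1.1) exists on $[0,T]$, and $\mathcal N_k\le C$ there.*

*Let $(\varpi,A)$ solve (1.3)–(1.4) with data $(\omega\circ Z,A^k)|_{t=0}$. Let $\eta_k$ and $\chi$ be the flows of $u$ and of $v[\varpi]+u_S[A]$. Then for $0\le t\le T$,*
$$
\|\omega\circ Z-\varpi\|_3+|A^k-A|_0+\sup_{y\in\mathbb D}\big|\eta_k(t,Z(0,y))-\chi(t,y)\big|\le Ck^{-1/4}.
$$

Suppose that no exceptional quartet has three of its four entries in the support of $A(0)$. Then $\mathcal X$ vanishes on sequences with that support. By uniqueness every $|A_n|$ is constant, and (1.3) is the classical Craik–Leibovich equation with a steady drift computed from the data. This applies, for example, to waves with a single wave number $\pm n$.

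**Corollary 2 (sharp threshold).** *Consider smooth data satisfying (1.2) and $\mathcal N_k(0)\le M$, with $(\omega\circ Z)|_{t=0}\to\varpi_0$ in $L^2$ as $k\to\infty$.*

1. *If $\mathcal W_k(0)=o(k^{1/2})$, then on every bounded time interval the vorticity and the particle trajectories converge to those of the Euler solution in $\mathbb D$ with initial vorticity $\varpi_0$.*
2. *If $\mathcal W_k(0)\to0$, then $u\circ Z$ also converges in $L^2$ to the Euler velocity.*
3. *For every $c>0$ there is such a family with $\mathcal W_k(0)\le ck^{1/2}$ for which neither the vorticity nor the trajectories converge to those of the Euler solution.*

Part 1 covers $\Omega_0=\mathbb D$ with any fixed smooth divergence-free velocity of zero mean, tangent to the boundary or not.

**Corollary 3 (lifespan).** *Let $k=1$. Smooth data satisfying (1.2) and*
$$|Z-z|_{m+1}+\|u\circ Z\|_m\le\varepsilon,\qquad \|\omega\circ Z\|_m\le\varepsilon^2$$
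*have lifespan at least $T_\varepsilon$, where $\varepsilon^2T_\varepsilon\to\infty$ as $\varepsilon\to0$.*

These results are two-dimensional. They use more derivatives than [DE1, DE2], and convergence is in weaker norms than those of the data. I have not tried to lower $m$.

### 1.3 Method

Sections 3 and 4 prove an energy estimate on the time scale $\varepsilon^{-2}$ whose growth rate depends only on a norm below the top one. Sections 5 and 6 show that this lower norm is governed by the averaged system, which is globally well posed. Together these facts give arbitrary $T$.

I use several known ideas: conformal coordinates, Alinhac's good unknown, normal forms [Sh], modified energies [HITW], filtering of fast oscillations [Sc], and Lagrangian averaging [AM]. The elimination of the lowest modes by (1.2) also appears in [LS].

## 2. Preliminaries

Put $\varepsilon=k^{-1/4}$ and replace $u(t,x)$ by $\varepsilon^2u(\varepsilon^2t,x)$. The surface tension becomes $1$ and the time interval becomes $[0,T\varepsilon^{-2}]$. The velocity is now $O(\varepsilon)$ and the vorticity is $O(\varepsilon^2)$. We use these units for (1.1) until the proof of Corollary 2, and write $\tau=\varepsilon^2t$ for the original time.

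### 2.1 Conformal formulation

On $\mathbb T$ let $\partial=\partial_\alpha$, and let $D$, $H$, $\Lambda$ have symbols $|n|$, $-i\operatorname{sgn}n$, $\lambda_n$. Thus $D=H\partial$ and $HD=-\partial$. Negative powers of $D$, and $\sqrt{D^2-1}$, are defined to annihilate constants. Let $\Pi$ project onto the frequencies $|n|\ge2$. For real $y$, let $\mathcal Sy$ be the holomorphic function with boundary values $y+iHy$.

In $\mathbb D$ set
$$\tilde\omega=\omega\circ Z,\qquad \mu=|Z'|^2\tilde\omega,\qquad \Psi=\psi\circ Z=\Delta^{-1}\mu,\qquad \phi\circ Z=\operatorname{Re}F,$$
with $F$ holomorphic. On $\mathbb T$ set
$$
\rho=\log|Z'|,\qquad p=\partial(\phi\circ Z),\qquad g=\partial_r\Psi=:\mathcal B\mu,\qquad \gamma=g_t,
$$
$$
h=e^{-\rho},\qquad \vartheta=1+D\rho,\qquad q=p+g,\qquad f=h^2Hp,\qquad b=h^2q-Hf.
$$
Then $Z'=\exp\mathcal S\rho$, $zF'=\mathcal S(Hp)$ and $\kappa=h\vartheta$. The normal and tangential velocities are $hHp$ and $hq$. The operator $\mathcal B$ maps $H^s(\mathbb D)$ to $H^{s+1/2}(\mathbb T)$ for $s\ge0$. By Green's formula,
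$$
\widehat{\mathcal B\mu}(j)=\frac1{2\pi}\int_{\mathbb D}\mu\,\bar z^{\,j}\qquad(j\ge0).\tag{2.1}
$$

The function $Z_t/(zZ')$ is holomorphic and is real at $0$. By the kinematic condition its real part on $\mathbb T$ is $f$. Hence $Z_t=zZ'\mathcal Sf$. Taking the real part of $\partial_t\log Z_\alpha$ gives
$$
\rho_t=Df+\rho_\alpha Hf+\vartheta f.\tag{2.2}
$$
Since $q=(u\circ Z)\cdot Z_\alpha$ and $u\circ Z-Z_t=bZ_\alpha$, equation (1.1) gives $q_t=\partial(-\kappa-\frac12|u|^2+u\cdot Z_t)$. That is,
$$
p_t=\partial\Big(-h\vartheta+\tfrac12h^2\big((Hp)^2-q^2\big)+qHf\Big)-\gamma.\tag{2.3}
$$
The vorticity is transported by a vector field tangent to $\mathbb T$:
$$
\tilde\omega_t+\mathbf v\cdot\nabla\tilde\omega=0,\qquad \mathbf v=\frac{\overline{F'}+\nabla^\perp\Psi}{|Z'|^2}-\frac{Z_t}{Z'}.\tag{2.4}
$$
The measure $\omega\,dx$ is transported as well, so $\mu_t=-\operatorname{div}(\mu\mathbf v)$ and $\gamma=-\mathcal B\operatorname{div}(\mu\mathbf v)$.

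Define the complex amplitude
$$
a=\Pi\big((D+1)^{-1}\rho\big)+i\Lambda^{-1}\Pi Hp,\qquad\text{that is,}\qquad a_n=\frac{\hat\rho_n}{|n|+1}+\frac{\operatorname{sgn}(n)\,\hat p_n}{\lambda_n}.
$$
The linearized equations are $\rho_t=(D+1)Hp$ and $p_t=-\partial(D-1)\rho$, which give $a_t=-i\Lambda a$.

Conditions (1.2) read
$$\int_{\mathbb D}|Z'|^2=\pi,\qquad \int_{\mathbb D}Z|Z'|^2=0,\qquad \int_{\mathbb T}Z\,Hp=0.$$
They do not involve the vorticity. Their linear parts are nonzero multiples of $\hat\rho_0$, $\hat\rho_{-1}$ and $\hat p_{-1}$. Also $\hat p_0=0$. By the implicit function theorem,
$$
(1-\Pi)(\rho,p)\ \text{is a real-analytic function of small }a\in H^3,\text{ of size }O(|a|_3^2).\tag{2.5}
$$

We use a top norm and a lower norm:
$$
K=1+\frac{|\rho|_m+|p|_{m-1/2}}{\varepsilon}+\frac{\|\tilde\omega\|_m}{\varepsilon^2},\qquad
L=1+\frac{|\rho|_{m-1/2}+|p|_{m-1}}{\varepsilon}+\frac{\|\tilde\omega\|_{m-1}}{\varepsilon^2}.
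$$
Assume $\varepsilon K\le\delta_0$, where $\delta_0=\delta_0(m)$ is small. Then $K$ is comparable to $1+\mathcal N_k$. Product and trace estimates give $\|Z'-1\|_m\lesssim\varepsilon L$ and
$$
\begin{aligned}
&\|\mathbf v\|_m\lesssim\varepsilon K,&&|g|_{m+1/2}\lesssim\varepsilon^2K,&&|\gamma|_{m-1/2}\lesssim\varepsilon^3LK,\\
&\|\mathbf v\|_{m-1}\lesssim\varepsilon L,&&|g|_{m-1/2}\lesssim\varepsilon^2L,&&|\gamma|_{m-3/2}\lesssim\varepsilon^3L^2 .
\end{aligned}\tag{2.6}
$$
We measure the vorticity at the same regularity as the velocity, which (2.4) permits. As a result $\gamma$ loses no derivative in (2.3).

### 2.2 Resonances

For squarefree $N$, define the *class*
$$I_N=\{n\in\mathbb Z:\ |n|\ge2,\ |n|^3-|n|=Ny^2\text{ for some integer }y\}.$$
The classes partition $\{|n|\ge2\}$. Each is finite, by Siegel's theorem that an affine elliptic curve has finitely many integer points [Si, Ch. IX]. Below, $n_{\min}$ and $n_{\max}$ are the least and greatest moduli of the frequencies involved.

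**Lemma 2.1.** *Let all $|n_i|\ge2$.*

1. *If $n_1+n_2+n_3=0$, then $|\lambda_{n_1}\pm\lambda_{n_2}\pm\lambda_{n_3}|\gtrsim n_{\min}n_{\max}^{1/2}$.*
2. *The number $\Phi=\lambda_{n_1}\pm\lambda_{n_2}\pm\lambda_{n_3}\pm\lambda_{n_4}$ is zero or satisfies $|\Phi|\gtrsim n_{\max}^{-11}$.*
3. *If $n_1+n_2=n_3+n_4$ and $\lambda_{n_1}+\lambda_{n_2}=\lambda_{n_3}+\lambda_{n_4}$, then $\{n_1,n_2\}=\{n_3,n_4\}$.*
4. *The entries of an exceptional quartet lie in one class. If $|n_1|\le|n_2|\le|n_3|$, then $|n_3|<|n_4|\le3|n_3|$ and $|n_4|\lesssim|n_2|^3$.*

*Proof.* Write $\lambda_x=xs(x)$ with $s(x)=\sqrt{x-1/x}$. For $x\ge2$ we have $s'(x)\ge1/(2\sqrt x)$.

(1) The moduli are $j\le n$ and $n+j$. The smallest combination is
$$\lambda_{n+j}-\lambda_n-\lambda_j\ge n\big(s(n+j)-s(n)\big)\ge \frac{nj}{2\sqrt{n+j}}.$$

(2) The algebraic integer $\Phi^2$ has at most eight conjugates, each of size $O(n_{\max}^3)$. If it is nonzero, their product has modulus at least $1$. Thus $\Phi^2\gtrsim n_{\max}^{-21}$.

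(3) For $x\ge2$, the second derivative of $\lambda_x$ has the sign of $3x^4-6x^2-1>0$. If we assign the values $1,\frac12,1$ at $-1,0,1$, the resulting sequence is strictly convex on $\mathbb Z$. The claim follows.

(4) Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. The three terms on the right of the second equation in (1.5) are positive, so all four entries lie in one class. Equations (1.5) also give $|n_3|<|n_4|\le3|n_3|$. Finally, $|n_4|^{1/2}\lesssim\lambda_{n_4}-\lambda_{n_3}\le2\lambda_{n_2}$. ∎

## 3. The equation for the top derivatives

### 3.1 Remainders

A *multiplier of order $d\in\frac12\mathbb Z$* is a Fourier multiplier $\mathsf m$ whose symbol has complete asymptotic expansions $\sum_{j\ge0}c_j^\pm|n|^{d-j/2}$ as $n\to\pm\infty$. For $|d|\le2$ and $|s|\le3$,
$$
|[\mathsf m,c]y|_s\lesssim|c|_{10}|y|_{s+d-1},\qquad |[H,c]y|_3\lesssim|c|_{10}|y|_{-3}.\tag{3.1}
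$$
The first bound follows from $|\mathsf m(n+j)-\mathsf m(n)|\lesssim\langle j\rangle^{4}\langle n\rangle^{d-1}$ and Young's inequality. The second holds because $\operatorname{sgn}(n+j)\ne\operatorname{sgn}n$ forces $|n|,|n+j|\le|j|$.

Regard $X=(\rho,p,g,\gamma)$ as four independent smooth functions, and put
$$\langle X\rangle_s=|\rho|_s+|p|_{s-1/2}+|g|_{s+1/2}+|\gamma|_{s-1/2}.$$
An *expression* is built from these functions, constants and exponentials $e^{c\rho}$ by finitely many sums, products and multipliers. By (2.2), (2.3) and $g_t=\gamma$, the time derivative of an expression in $\rho,p,g$ is again an expression.

Expressions make sense for complex-valued $X$. We write $G\in\mathcal O_s$ if, for all such $X$,
$$|G(X)|_s\le C(\langle X\rangle_{m-1})\,\langle X\rangle_m,$$
with $C(\cdot)$ increasing. We write $\equiv_s$ for equality modulo $\mathcal O_s$. Let $G_j$ be the part of $G$ that is homogeneous of degree $j$. Cauchy's inequality for the entire function $\lambda\mapsto G(\lambda X)$ gives
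$$
G\in\mathcal O_s\ \Longrightarrow\ |G_j(X)|_s\le C\langle X\rangle_{m-1}^{j-1}\langle X\rangle_m,\tag{3.2}
$$
with $C$ independent of $j$.

We use three rules.

- For $j\le m$, we have $\partial^j\rho\in\mathcal O_{m-j}$ and $\partial^jg\in\mathcal O_{m-j+1/2}$. The $j$-th derivatives of $p,q,f,\gamma$ lie in $\mathcal O_{m-j-1/2}$.
- In each Leibniz expansion below, at most one factor carries more than $m-15$ derivatives. The other factors, which we call *coefficients*, are bounded in $H^{10}$ by $C(\langle X\rangle_{m-1})$. Multiplication by a coefficient preserves $\mathcal O_s$ for $|s|\le3$.
- By (3.1), we may commute $H$ with coefficients and replace $H^2$ by $-1$, up to smoothing errors. With $D_t=\partial_t+b\partial$, the commutator $[D_t,\mathsf m]=[b,\mathsf m]\partial$ has the order of $\mathsf m$.

### 3.2 Symmetrization

Let $l=m-1$, $R=\partial^l\rho\in\mathcal O_1$ and $P=\partial^lp\in\mathcal O_{1/2}$. Introduce the operators
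$$
\mathcal J=q-(Hp)H,\qquad \mathcal M=\vartheta-l\rho_\alpha H,\qquad \Gamma=h^{1/2}DhD^{1/2},\qquad\Gamma^*=D^{1/2}hDh^{1/2},
$$
in which functions act by multiplication. Define successively
$$
\tilde R=h^lR,\qquad Y=P-\mathcal JR,\qquad S=h^{l+1}HY,\qquad \Sigma=S+D^{-1}\mathcal MS,
$$
$$
U=h^{1/2}D\tilde R+\big(\sqrt{D^2-1}-D\big)R,\qquad V=D^{1/2}\Sigma,\qquad w=U+iV.\tag{3.3}
$$
Then $w\in\mathcal O_0$, meaning that $U,V\in\mathcal O_0$. Its linear part is
$$w_1=\partial^l\big(\sqrt{D^2-1}\,\rho+iD^{-1/2}(D+1)Hp\big).$$

**Lemma 3.1.** *We have $w_t=-i\Lambda w+\mathcal Aw+G$, where*
$$
\mathcal Aw=(\Gamma-D^{3/2})V-i(\Gamma^*-D^{3/2})U-bw_\alpha-\tfrac12b_\alpha w ,
$$
*the remainder $G$ lies in $\mathcal O_0$, and $G_1=-i\partial^lD^{-1/2}(D+1)H\gamma$.*

*Proof.* Leibniz's rule gives
$$\partial^lf\equiv_2h^2HP-2fR+2lhh_\alpha H\partial^{l-1}p.$$
For the three terms of (2.2) we obtain
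$$
\begin{aligned}
\partial^lDf&\equiv_1-h^2P_\alpha-(2l+2)hh_\alpha P-2fDR,\\
\partial^l(\rho_\alpha Hf)&\equiv_1(Hf)R_\alpha+hh_\alpha P,\\
\partial^l(\vartheta f)&\equiv_1fDR+h^2\vartheta HP .
\end{aligned}
$$
Add these and $bR_\alpha$. Since $h^2\mathcal JR_\alpha=h^2qR_\alpha-fDR$ and $P\equiv_1Y$,
$$
D_tR\equiv_1-h^2Y_\alpha-(2l+1)hh_\alpha Y+h^2\vartheta HY.\tag{3.4}
$$

For the three terms inside the derivative in (2.3),
$$
\begin{aligned}
-\partial^l(h\vartheta)&\equiv_{3/2}-hDR-lh_\alpha HR+h\vartheta R,\\
\tfrac12\partial^l\big(h^2((Hp)^2-q^2)\big)&\equiv_{3/2}fHP-h^2qP-h^2\big((Hp)^2-q^2\big)R,\\
\partial^l(qHf)&\equiv_{3/2}(Hf)P-h^2qP-2qfHR .
\end{aligned}
$$
Up to smoothing errors, the last two lines add up to
$$-bP-h^2\mathcal JP+h^2\mathcal J^2R=-bP-h^2\mathcal JY.$$
Hence
$$D_tP\equiv_{1/2}-hDR_\alpha-(l+1)h_\alpha DR+h\vartheta R_\alpha-h^2\mathcal JY_\alpha.$$
By (3.4), $D_t(\mathcal JR)\equiv_{1/2}-h^2\mathcal JY_\alpha$. Subtracting,
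$$
D_tY\equiv_{1/2}-hDR_\alpha-(l+1)h_\alpha DR+h\vartheta R_\alpha.\tag{3.5}
$$

Apply $h^l$ to (3.4) and $h^{l+1}H$ to (3.5). Using $h_\alpha=-h\rho_\alpha$, we get
$$
D_t\tilde R\equiv_1h(D+\mathcal M)S\equiv_1hD\Sigma,
$$
$$
D_tS\equiv_{1/2}h^2\tilde R_{\alpha\alpha}+(1-l)hh_\alpha\tilde R_\alpha+h^2\vartheta D\tilde R=h\partial(h\partial\tilde R)+h^2\mathcal MD\tilde R .
$$
It follows that
$$D_t(D^{-1}\mathcal MS)\equiv_{1/2}-D^{-1}\mathcal Mh^2D^2\tilde R\equiv_{1/2}-h^2\mathcal MD\tilde R.$$
Therefore $D_t\Sigma\equiv_{1/2}-hD(hD\tilde R)$. The multiplier $\sqrt{D^2-1}-D$ has order $-1$, so
$$D_tU\equiv_0\Gamma V,\qquad D_tV\equiv_0-\Gamma^*U.$$
Since $b_\alpha w$ and $(\Lambda-D^{3/2})w$ lie in $\mathcal O_0$, this proves $G\in\mathcal O_0$.

The expression $\mathcal Aw$ has no linear part. Thus $G_1=(\partial_t+i\Lambda)w_1$, computed with the linear parts of (2.2) and (2.3). This is the stated formula. ∎

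For real $X$, the operator $\mathcal A$ is skew-symmetric for the real inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$ on $L^2(\mathbb T)$. By (3.1), when $\varepsilon K\le\delta_0$,
$$
\mathcal A=\mathcal A_0+\mathcal A',\qquad\mathcal A_0=-i(h^{3/2}-1)D^{3/2}-b\partial,\tag{3.6}
$$
where $\mathcal A'$ and $\mathcal A_0+\mathcal A_0^*$ map $H^s$ to $H^{s-1/2}$ with norm $O(\varepsilon L)$ for $|s|\le1$.

## 4. The energy estimate

**Proposition 4.1.** *If $\varepsilon K\le\delta_0$ on $[0,t]$, then*
$$K(t)\le C_0K(0)\exp\Big(C_0\,\varepsilon^2\int_0^tL^2\,dt'\Big),\qquad C_0=C_0(m).$$

### 4.1 Removing a cubic term

Write $w^+=w$ and $w^-=\bar w$.

**Lemma 4.2.** *Let $\mathcal C(w)$ be a real cubic form with $|\mathcal C(w)|\lesssim|w|_0^3$. Suppose that it is a finite sum of terms $\int\prod_{i=1}^3\mathsf m_i\Pi w^{\sigma_i}$, in which the orders of the $\mathsf m_i$ add up to at most $d=-20$. Then there is a real cubic form $\mathcal E_3$ such that*
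$$d\mathcal E_3(w)[-i\Lambda w]=\mathcal C(w),\qquad \mathcal E_3(w)=\operatorname{Re}\langle N(w)w,w\rangle+\mathcal R(w,w,w).$$
*Here $N(w)$ is a finite sum of operators $\ell(w)\,\mathsf n$, where $\mathsf n$ is a multiplier of order at most $-\frac12$ and $\ell$ is real-linear with $|\ell(w)|_{10}\lesssim|w|_{-2}$. The form $\mathcal R$ is symmetric and real-trilinear, and*
$$|\mathcal R(y,w,w)|\lesssim|y|_{-3/2}|w|_{-1/2}|w|_0.$$

*Proof.* Write
$$\mathcal C(w)=\sum_\sigma\sum_{n_1+n_2+n_3=0}C^\sigma(n_1,n_2,n_3)\prod_i\widehat{w^{\sigma_i}}(n_i),$$
with a symmetrized symbol. By polarization, $C^\sigma$ is bounded. Let $\mathcal E_3$ be the real part of the form with symbol $E^\sigma=iC^\sigma/\Phi$, where $\Phi=\sum\sigma_i\lambda_{n_i}$. This is well defined by Lemma 2.1(1), and it satisfies the first identity.

Consider frequencies $(j,n,-n-j)$ with $2\le|j|\le|n|/4$. Expand the two high-frequency symbols asymptotically, and expand the powers of $1+j/n$ by Taylor's formula. Each term and each remainder is $O(|j|^{d-r}|n|^r)$ for some $r\in\frac12\mathbb Z$. Those with $r\le-1$ are $O(|j|^{d+1}|n|^{-1})$.

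For fixed $j$, the symbol $C^\sigma$ stays bounded as $n\to\pm\infty$. So the coefficients of all positive powers of $|n|$ cancel. With $\pm=\operatorname{sgn}n$, this gives
$$
C^\sigma=C_0^\pm(j)+C_1^\pm(j)|n|^{-1/2}+O(|j|^{d+1}|n|^{-1}),\qquad |C^\pm_0|\lesssim|j|^d,\quad|C^\pm_1|\lesssim|j|^{d+1/2}.
$$
In particular $|C^\sigma|\lesssim n_{\min}^d$. This bound is immediate when the three frequencies are comparable.

If the three frequencies are comparable, or if the two high frequencies carry the same sign $\sigma_i$, then $|\Phi|\gtrsim n_{\max}^{3/2}$. In these cases $|E^\sigma|\lesssim n_{\min}^dn_{\max}^{-3/2}$.

Up to permutation, the remaining case is $|j|\le|n|/4$ with $(\sigma_2,\sigma_3)=(+,-)$. There
$$\Phi=\Phi_0+\sigma_1\lambda_j+O(j^2|n|^{-1/2}),\qquad\Phi_0=\mp\tfrac32j|n|^{1/2}.$$
Since $|\Phi|\gtrsim|\Phi_0|$ and $|\Phi-\Phi_0|\lesssim|j|^{3/2}$,
$$\Phi^{-1}=\Phi_0^{-1}-\sigma_1\lambda_j\Phi_0^{-2}+O(|n|^{-3/2}).$$
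Consequently
$$
E^\sigma=e_0^\pm(j)|n|^{-1/2}+e_1^\pm(j)|n|^{-1}+O(|j|^d|n|^{-3/2}),\qquad|e_0^\pm|+|e_1^\pm|\lesssim|j|^d.
$$

Sum the two explicit terms over all $|j|\ge2$, $n\neq0$, $\sigma_1=\pm$, and over the permutations. This defines $\langle N(w)w,w\rangle$, and $N$ has the stated form. In the added region $|j|>|n|/4$, the explicit terms are $O(n_{\max}^d)$. Hence the symbol of the remainder is $O(\langle n_{\min}\rangle^{-18}\langle n_{\max}\rangle^{-3/2})$ everywhere. Young's inequality, with the lowest frequency in $\ell^1$, gives the bound on $\mathcal R$. ∎

### 4.2 The waves

By (2.6), $\langle X\rangle_m\lesssim\varepsilon K$ and $\langle X\rangle_{m-1}\lesssim\varepsilon L$. The definition (3.3) also gives $|w|_{-1}\le C(\langle X\rangle_{m-1})\langle X\rangle_{m-1}$ for complex $X$. Cauchy's inequality, as in (3.2), yields
$$
|w-w_1|_0+|G|_0\lesssim\varepsilon^2LK,\qquad|w-w_1|_{-1}\lesssim\varepsilon^2L^2,\qquad|G-G_2(X)|_0\lesssim\varepsilon^3L^2K.\tag{4.1}
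$$
In particular $|w|_{-1/2}\lesssim\varepsilon L$. By (2.5), $K$ is comparable to $1+\varepsilon^{-1}|w|_0+\varepsilon^{-2}\|\tilde\omega\|_m$.

Let $X[w]=(\rho',p',0,0)$ be the real state with frequencies $|n|\ge2$ that satisfies $w_1(X[w])=\Pi w$. Its components are multipliers of orders $-m$ and $\frac12-m$, applied to $\operatorname{Re}w$ and $\operatorname{Im}w$ respectively. By (2.5), (2.6) and (4.1),
$$\langle X-X[w]\rangle_m\lesssim\varepsilon^2LK,\qquad\langle X-X[w]\rangle_{m-1}+|w-\Pi w|_0\lesssim\varepsilon^2L^2.$$
Polarizing (3.2) gives
$$|G_2(X,X')|_0\lesssim\langle X\rangle_{m-1}\langle X'\rangle_m+\langle X\rangle_m\langle X'\rangle_{m-1}.$$
Since $\mathcal A$ is skew-symmetric, we conclude that
$$
\frac d{dt}|w|_0^2=2\operatorname{Re}\langle G,w\rangle=\mathcal C(w)+O(\varepsilon^4L^2K^2),\qquad\mathcal C(w):=2\operatorname{Re}\langle G_2(X[w]),\Pi w\rangle.\tag{4.2}
$$

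We check that Lemma 4.2 applies. By (3.2), $|\mathcal C(w)|\lesssim|w|_0^3$. To count orders, give $\rho$ weight $0$ and $p$ weight $\frac12$. Let weights add in products, and let a multiplier add its order. For $g=\gamma=0$, all terms of $w$ have weight at most $m$. Each of $\partial_t$, $\Lambda$ and $\mathcal A$ raises the weight by at most $\frac32$. So $G_2$ has weight at most $m+\frac32$. After we substitute $X[w]$, the total order in $\mathcal C$ is at most $\frac32-m\le-20$.

Put $y=\mathcal Aw+G$, so that $|y|_{-3/2}\lesssim\varepsilon^2LK$. Write $N=N(w)$. Then
$$
\frac d{dt}\mathcal E_3(w)-\mathcal C(w)=3\mathcal R(y,w,w)+\operatorname{Re}\langle N(y)w,w\rangle+\operatorname{Re}\big(\langle Ny,w\rangle+\langle Nw,y\rangle\big).
$$
The first two terms are $O(|y|_{-3/2}|w|_{-1/2}|w|_0)=O(\varepsilon^4L^2K^2)$.

In the last term, split $y$ by (3.6). The operator $N$ gains half a derivative, with norm $O(\varepsilon L)$, and $|\mathcal A'w+G|_{-1/2}\lesssim\varepsilon^2LK$. So the part $\mathcal A'w+G$ contributes $O(\varepsilon^4L^2K^2)$. The part $\mathcal A_0w$ contributes
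$$\operatorname{Re}\big\langle\big([N,\mathcal A_0]+(\mathcal A_0+\mathcal A_0^*)N\big)w,w\big\rangle.$$
By (3.1) and (3.6), the operator here is bounded on $L^2$ with norm $O(\varepsilon^2L^2)$. Together with (4.2), this proves
$$
\frac d{dt}\big(|w|_0^2-\mathcal E_3(w)\big)=O(\varepsilon^4L^2K^2),\qquad|\mathcal E_3(w)|\lesssim\delta_0|w|_0^2.\tag{4.3}
$$

### 4.3 The vorticity

The field $\mathbf v$ has size $\varepsilon$, but its leading part is a time derivative. Write
$$
\zeta=Z-z=\sum_{n\ge0}c_nz^{n+1},\qquad\theta=\sum_{n\ge1}c_nz^{n-1},\qquad\xi=\bar\theta-\zeta .
$$
The map $\zeta\mapsto\theta$ is bounded on holomorphic functions in each $H^s(\mathbb D)$. The leading term of $\zeta_t=zZ'\mathcal Sf$ is $z^2F'$. Hence $\xi_t$ and $\mathbf v$ have the same leading term,
$$\mathbf v_1=\overline{F'}-z^2F'.$$
Product estimates in (2.4) give
$$
\|\xi\|_{m+1}\lesssim\varepsilon L,\qquad\|\mathbf v-\xi_t\|_m\lesssim\varepsilon^2LK,\qquad\|\mathbf v-\xi_t\|_{m-1}\lesssim\varepsilon^2L^2.\tag{4.4}
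$$

Let $\sigma$ be any smooth solution of $\sigma_t+\mathbf v\cdot\nabla\sigma=0$. Since $\mathbf v$ is tangent to $\mathbb T$, we have $\frac d{dt}\|\sigma\|_m^2=\mathcal T(\mathbf v,\sigma)$, where
$$
\mathcal T(\mathbf y,\sigma)=\sum_{|\beta|\le m}\int_{\mathbb D}\Big((\operatorname{div}\mathbf y)|\nabla^\beta\sigma|^2-2\,\nabla^\beta\sigma\,[\nabla^\beta,\mathbf y\cdot\nabla]\sigma\Big) .
$$
Each integrand is a sum of products of one derivative of $\mathbf y$ and two derivatives of $\sigma$. Each order is at most $m$, and the total order is at most $2m+1$. Placing the factor of lowest order in $L^\infty$ gives
$$
|\mathcal T(\mathbf y,\sigma)|\lesssim\mathcal T^*(\mathbf y):=\|\mathbf y\|_{m-1}\|\sigma\|_m^2+\|\mathbf y\|_m\|\sigma\|_{m-1}\|\sigma\|_m.\tag{4.5}
$$

Differentiate $\mathcal T(\xi,\sigma)$ using the identities
$$\frac d{dt}\int_{\mathbb D} I=\int_{\mathbb D}(\partial_t+\mathbf v\cdot\nabla+\operatorname{div}\mathbf v)I,\qquad(\partial_t+\mathbf v\cdot\nabla)\nabla^\beta\sigma=-[\nabla^\beta,\mathbf v\cdot\nabla]\sigma.$$
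The result is $\mathcal T(\xi_t,\sigma)$ plus integrals of products of derivatives of $\xi,\mathbf v,\sigma,\sigma$. In these products the order on $\xi$ is at most $m+1$, the other orders are at most $m$, and the total is at most $2m+2$.

The two lowest orders are therefore at most $(2m+2)/3\le m-3$, and we place those two factors in $L^\infty$. So these integrals are $O(\|\xi\|_{m+1}\mathcal T^*(\mathbf v))$. By (2.6), (4.4) and (4.5),
$$
\frac d{dt}\big(\|\sigma\|_m^2-\mathcal T(\xi,\sigma)\big)\lesssim\varepsilon^2\big(L^2\|\sigma\|_m^2+LK\|\sigma\|_{m-1}\|\sigma\|_m\big),\qquad|\mathcal T(\xi,\sigma)|\lesssim\delta_0\|\sigma\|_m^2.\tag{4.6}
$$

*Proof of Proposition 4.1.* Take $\sigma=\varepsilon^{-2}\tilde\omega$ and
$$\mathcal E=1+\varepsilon^{-2}\big(|w|_0^2-\mathcal E_3(w)\big)+\|\sigma\|_m^2-\mathcal T(\xi,\sigma).$$
For small $\delta_0$, the quantity $\mathcal E$ is comparable to $K^2$. By (4.3) and (4.6), $\frac d{dt}\mathcal E\lesssim\varepsilon^2L^2\mathcal E$. Gronwall's inequality completes the proof. ∎

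## 5. Averaging

In this section we assume $K\le\bar K$ on an interval $[0,t_*]\subset[0,T\varepsilon^{-2}]$. We take $\varepsilon$ small, and constants may depend on $\bar K$ and $T$. We can now afford to lose derivatives.

### 5.1 The amplitudes

Taylor expand (2.2) and (2.3), and eliminate the low modes by (2.5). This gives
$$
a_t=-i\Lambda a+Q_2(a)+Q_3(a)+Q(\mu;a)+O(\varepsilon^4)\quad\text{in }H^{m-2}.\tag{5.1}
$$
Here $Q_2$ and $Q_3$ are the quadratic and cubic terms of the irrotational problem. The term $Q(\mu;a)$ is bilinear and has size $\varepsilon^3$.

**The irrotational terms.** By rotation invariance, the $n$-th component of $Q_j$ is a sum of monomials $\prod_i(a_{n_i})^{\sigma_i}$ with $\sum\sigma_in_i=n$. The weight count of Section 4.2 bounds the coefficients by $Cn_{\max}^4$ for $Q_2$ and, generously, by $Cn_{\max}^8$ for $Q_3$.

The irrotational equations and the constraints are invariant under $(\rho,p)(t,\alpha)\mapsto(\rho,p)(-t,-\alpha)$. This map sends $a_n(t)$ to $\overline{a_n(-t)}$. Hence all coefficients of $Q_2$ and $Q_3$ are purely imaginary.

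The *divisor* of a monomial in the $n$-th component is $\Phi=\lambda_n-\sum\sigma_i\lambda_{n_i}$. For a polynomial vector field $Q$, let $Q^{\rm res}$ consist of the monomials with $\Phi=0$. Let $Q^\flat$ consist of the other monomials, each multiplied by $i/\Phi$. Then
$$
dQ^\flat(a)[-i\Lambda a]+i\Lambda Q^\flat(a)=Q^{\rm res}(a)-Q(a).\tag{5.2}
$$
By Lemma 2.1(1), $Q_2^{\rm res}=0$, and $Q_2^\flat$ has real coefficients of size $O(n_{\max}^4)$. Thus
$$\tilde Q_3=Q_3+dQ_2^\flat[Q_2]$$
has imaginary coefficients of size $O(n_{\max}^8)$. By Lemma 2.1(3), we can write
$$
i\,(\tilde Q_3^{\rm res})_n(a)=\sum_j\nu_{nj}|a_j|^2a_n+\mathcal X_n(a),\tag{5.3}
$$
where the $\nu_{nj}$ are real and $\mathcal X$ is supported on exceptional quartets. All these coefficients are $O(n_{\max}^8)$. Formula (5.3) defines the terms in (1.4). By Lemma 2.1(2), the coefficients of $\tilde Q_3^\flat$ are $O(n_{\max}^{19})$.

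**The vorticity term.** Since $Hf=-p+O(\varepsilon^2)$, the terms of (2.3) that contain the vorticity add up to $B(\mu)p+O(\varepsilon^4)$, where
$$B(\mu)p=-2\partial(p\,\mathcal B\mu)+\mathcal B\operatorname{div}(\mu\mathbf v_1).$$
So $Q(\mu;a)=i\Lambda^{-1}\Pi HB(\mu)\Pi p$.

A monomial of $Q$ has divisor $\lambda_n\pm\lambda_{n'}$. This is either zero or at least $1$ in modulus, and it can vanish only if $|n'|=|n|$. To find the resonant part, take $n\ge2$ and $F'=cz^{n-1}$. Then
$$p=\tfrac i2\big(ce^{in\alpha}-\bar ce^{-in\alpha}\big),\qquad\mathbf v_1=\bar c\bar z^{n-1}-cz^{n+1}.$$
By (2.1) and an integration by parts,
$$
\widehat{B(\mu)p}(n)=\frac n{2\pi}\int_{\mathbb D}\mu\,(c-\bar c\bar z^{2n})-\frac n{2\pi}\int_{\mathbb D}\mu\,(c|z|^{2n-2}-\bar c\bar z^{2n})=-2i\beta_n[\mu]\,\hat p_n .
$$
The terms in $\bar c$, which would scatter mode $-n$ into mode $n$, cancel. By conjugation, the identity between the outer terms also holds for negative $n$. Since $\operatorname{sgn}(n)\hat p_n/\lambda_n=\frac12(a_n-\overline{a_{-n}})$, we obtain
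$$
Q^{\rm res}_n(\mu;a)=-i\beta_n[\mu]\,a_n.\tag{5.4}
$$
We also have $|B(\mu)p|_{27}\lesssim\|\mu\|_{28}|p|_{28}$. So the matrix entries of $B(\mu)$ are $O(\|\mu\|_{28}|n|^{-27}|n'|^{28})$, and
$$|Q^\flat(\mu;a)|_{25}\lesssim\|\mu\|_{28}|a|_{31}.$$

**The normal form.** Set
$$a^\sharp=a+Q_2^\flat(a)+\tilde Q_3^\flat(a)+Q^\flat(\mu;a).$$
The coefficient bounds give $|a^\sharp-a|_{25}=O(\varepsilon^2)$. Differentiate in time, using (5.1), (5.2) and $\|\mu_t\|_{m-1}=O(\varepsilon^3)$. This gives
$$
a^\sharp_t+i\Lambda a^\sharp=\tilde Q_3^{\rm res}(a)+Q^{\rm res}(\mu;a)+O(\varepsilon^4)\quad\text{in }L^2.\tag{5.5}
$$
With the same error, we may replace $a$ by $a^\sharp$ and $\mu$ by $\tilde\omega$ on the right.

**Lemma 5.1.** *Equation (1.4) conserves $\sum_{n\in I_N}(n^2-1)|A_n|^2$ for each class $I_N$.*

*Proof.* The irrotational flow conserves the energy
$$E=\pi\sum_{n\ne0}\frac{|\hat p_n|^2}{|n|}+\int_{\mathbb T}(e^\rho-1).$$
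The area constraint gives $\hat\rho_0=-\sum_{n\neq0}|\hat\rho_n|^2/(|n|+1)$ up to cubic terms. Hence the Taylor expansion of $E$ begins with
$$
E_2=\pi\sum(n^2-1)|a_n|^2.\tag{5.6}
$$
Set $\mu=0$, and write $E=E_2+\tilde E_3+\tilde E_4+\cdots$ as a formal power series in $a^\sharp$. Every coefficient is a finite sum, by the condition $\sum\sigma_in_i=n$. By (5.5), the quartic part of the conservation law is
$$dE_2[\tilde Q_3^{\rm res}]+d\tilde E_4[-i\Lambda a^\sharp]=0.$$
The first term contains only monomials invariant under the linear flow. The second contains none of these. So both terms vanish, and
$$\sum_n(n^2-1)\operatorname{Im}\big(\bar A_n\mathcal X_n(A)\big)=0$$
identically. Apply this identity to the restriction of $A$ to $I_N$. By Lemma 2.1(4), $\mathcal X$ does not couple different classes. The other terms of (1.4) preserve each $|A_n|$. ∎

### 5.2 Transported quantities

**Lemma 5.2.** *Let $\sigma_t+\mathbf v\cdot\nabla\sigma=0$ and $\|\sigma(0)\|_m=O(1)$. Then $\|\sigma\|_m=O(1)$, and there is a function $\sigma^\sharp$ with $\|\sigma^\sharp-\sigma\|_4=O(\varepsilon)$ and*
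$$
\sigma^\sharp_t+\big(v[\tilde\omega]+u_S[a]\big)\cdot\nabla\sigma^\sharp=O(\varepsilon^3)\quad\text{in }H^3.
$$

*Proof.* The bound on $\sigma$ follows from (4.6). Errors below are measured in $C^5(\overline{\mathbb D})$.

On $\mathbb T$ the kinematic condition reads
$$\operatorname{Re}(zF')=\operatorname{Re}(\overline{zZ'}Z_t)=\dot c_0+\operatorname{Re}(z\theta_t)+\operatorname{Re}(\overline{z\zeta'}\zeta_t).$$
Thus $F'=\theta_t+F_2$, where $zF_2$ is $\mathcal S$ applied to the mean-zero part of $\operatorname{Re}(\overline{z\zeta'}\zeta_t)$. Expanding (2.4),
$$
\mathbf v=\xi_t+v[\tilde\omega]+\mathbf v_2+O(\varepsilon^3),\qquad\mathbf v_2=\overline{F_2}-2(\operatorname{Re}\zeta')\,\bar\theta_t+\zeta'\zeta_t .
$$
Put $\sigma^\flat=\sigma+\xi\cdot\nabla\sigma+\frac12\nabla^2\sigma(\xi,\xi)$. Direct differentiation gives
$$
\sigma^\flat_t=-\big(v[\tilde\omega]+\mathcal V\big)\cdot\nabla\sigma+O(\varepsilon^3),\qquad\mathcal V=\mathbf v_2+\xi\cdot\nabla\xi_t.\tag{5.7}
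$$

The field $\mathcal V=\sum_{n,n'}\mathcal V_{nn'}(c_n,\dot c_{n'})$ is real-bilinear, with coefficients of size $O(\langle n\rangle^7\langle n'\rangle^7)$ in $C^5$. By (2.5), the numbers $c_0,c_1,\dot c_0,\dot c_1$ are $O(\varepsilon^2)$, so we may omit them. For $n\ge2$,
$$
c_n=a_n+\overline{a_{-n}},\qquad\dot c_n=-i\lambda_n\big(a_n-\overline{a_{-n}}\big),\tag{5.8}
$$
up to errors that are $O(\varepsilon^2)$ in $H^{m-2}$.

For $n\ne n'$, insert (5.8). Each resulting quadratic monomial in $a$ oscillates under the linear flow with frequency $|\lambda_n\pm\lambda_{n'}|\ge1$. Divide by these frequencies and use $a_t=-i\Lambda a+O(\varepsilon^2)$. This writes the off-diagonal sum as the time derivative of an $O(\varepsilon^2)$ field, plus $O(\varepsilon^3)$.

For $n=n'$, the product $\overline{z\zeta'}\zeta_t$ is constant on $\mathbb T$, so $F_2$ does not contribute. With $c=c_n$ and $\xi=\bar c\bar z^{n-1}-cz^{n+1}$, we find
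$$
\mathcal V_{nn}=(n-1)\,c\dot{\bar c}\,z|z|^{2n-4}+\partial_t\Big((n+1)c^2z^{2n+1}-(n+1)|c|^2z|z|^{2n-2}-n\bar c^2\bar z^{2n-1}\Big).
$$
Now $c\dot{\bar c}=\frac12\partial_t|c|^2+i\operatorname{Im}(c\dot{\bar c})$. By (5.8), $\operatorname{Im}(c\dot{\bar c})=\lambda_n(|a_n|^2-|a_{-n}|^2)$ up to cubic errors.

Summing over $n$ and $n'$, we obtain
$$\mathcal V=u_S[a]+\partial_t\mathbf y+O(\varepsilon^3),\qquad\mathbf y=O(\varepsilon^2).$$
By (5.7), the function $\sigma^\sharp=\sigma^\flat+\mathbf y\cdot\nabla\sigma$ has the required properties. ∎

Apply Lemma 5.2 to $\sigma=\varepsilon^{-2}\tilde\omega$, and call the result $\varpi^\sharp$. Put $A^\sharp=\varepsilon^{-1}e^{it\Lambda}a^\sharp$. Resonant vector fields commute with $e^{it\Lambda}$, and $u_S$ is invariant under it. So (5.3)–(5.5) and Lemma 5.2 prove the following.

**Proposition 5.3.** *We have*
$$\|\varpi^\sharp-\varepsilon^{-2}\tilde\omega\|_4+|A^\sharp-\varepsilon^{-1}e^{it\Lambda}a|_{25}=O(\varepsilon).$$
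*As a function of $\tau=\varepsilon^2t$, the pair $(\varpi^\sharp,A^\sharp)$ solves (1.3)–(1.4) with an error $O(\varepsilon)$ in $H^3\times L^2$.*

## 6. The averaged system

**Lemma 6.1 (stability).** *Let $(\varpi,A)$ solve (1.3)–(1.4) on $[0,T]$. Let $(\varpi',A')$ solve the same system with an error at most $\delta$ in $H^3\times L^2$. Suppose both pairs are bounded by $M'$ in $H^4\times H^{25}$. Then $\mathsf d=\|\varpi-\varpi'\|_3+|A-A'|_0$ satisfies*
$$\mathsf d(\tau)\le C(M',T)\,(\mathsf d(0)+\delta).$$

*Proof.* The two transport fields are divergence-free and tangent to $\mathbb T$. They are bounded in $H^4$ and differ by $O(\mathsf d)$ in $H^3$. The transport estimate gives $\frac d{d\tau}\|\varpi-\varpi'\|_3\lesssim\mathsf d+\delta$.

The factor multiplying $A_n$ in (1.4) is real. So only the difference of the two factors contributes to $\frac d{d\tau}|A-A'|_0$. This difference is $O(|n|^8\mathsf d)$, and $|A|_8$ is bounded.

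Finally, $|\mathcal X(A)-\mathcal X(A')|_0\lesssim|A-A'|_0$. Indeed, each term of the difference contains one factor of $A-A'$ and two other factors. By Lemma 2.1(4), one of those two has frequency $\gtrsim n_{\max}^{1/3}$. It therefore absorbs the coefficient $n_{\max}^8$ at the cost of $24$ derivatives, and Young's inequality applies. Gronwall's inequality completes the proof. ∎

*Proof of Theorem 1(a).* We first prove the a priori bound
$$
\sup_{[0,T]}\big(\|\varpi\|_m+|A|_{m+1}\big)\le M_1(M_0,T)\quad\text{for data of norm at most }M_0.\tag{6.1}
$$
Let $A^N$ be the restriction of $A$ to $I_N$. In an exceptional quartet, Lemma 2.1(4) gives $|n_4|^{2s+8}\lesssim|n_2|^{24}|n_3|^s|n_4|^s$. By Young's inequality,
$$
\frac d{d\tau}|A^N|_s^2\le C_*|A^N|_{25}^2\,|A^N|_s^2\qquad(s=25,\ m+1),\tag{6.2}
$$
with $C_*$ independent of $N$.

Let $n_N=\min_{n\in I_N}|n|$. Then $|A^N(0)|_{25}\le M_0/n_N$. If $n_N^2\ge2C_*TM_0^2$, then (6.2) with $s=25$ gives $|A^N|_{25}^2\le2M_0^2$ on $[0,T]$.

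Only finitely many classes remain. Each of them is finite, so Lemma 5.1 bounds $|A^N|_{25}$ on it. Hence $\sup_N|A^N|_{25}\le C(M_0,T)$. Using (6.2) with $s=m+1$ and summing over $N$ now bounds $|A|_{m+1}$.

It follows that $\|u_S[A]\|_{C^m}\lesssim|A|_{m+1}^2$ is bounded. The norm $\|\varpi\|_{L^\infty}$ is conserved. The classical estimates for the planar Euler equation read
$$
\frac d{d\tau}\|\varpi\|_m\lesssim\big(\|\nabla v\|_{L^\infty}+\|\varpi\|_{L^\infty}+\|u_S\|_{C^m}\big)\|\varpi\|_m,
$$
$$
\|\nabla v\|_{L^\infty}\lesssim(1+\|\varpi\|_{L^\infty})\log(e+\|\varpi\|_m).
$$
They complete the proof of (6.1).

If $A(0)$ is supported in finitely many classes, this support is preserved. The system is then the Euler equation with a smooth tangent drift, coupled to finitely many ordinary differential equations. The usual iteration for the Euler equation, bounded in $H^m$ and contracting in $L^2$, gives a local solution. By (6.1) it is global.

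For general data, truncate $A(0)$ to increasing finite unions of classes. By (6.1) and Lemma 6.1, the corresponding solutions converge to a solution satisfying (6.1). Lemma 6.1 also gives uniqueness. ∎

## 7. Proofs of the main results

*Proof of Theorem 1(b).* For small $\varepsilon$, both $K(0)$ and the norm of the averaged data are at most some $M_0=M_0(M)$. Let $M_1$ be given by (6.1). By (2.5), whenever $K\le\bar K$ and $\varepsilon$ is small depending on $\bar K$,
$$
L\le C_1\big(1+\varepsilon^{-1}|a|_{m+1/2}+\varepsilon^{-2}\|\tilde\omega\|_{m-1}\big),\qquad C_1=C_1(m).\tag{7.1}
$$
Taking $C_0\ge1$, define
$$\bar K=2C_0M_0\exp\big(C_0C_1^2(M_1+2)^2T\big).$$

**The bootstrap.** Suppose that the smooth solution satisfies $K\le\bar K$ on $[0,t_*]\subset[0,T\varepsilon^{-2}]$. Proposition 5.3 and Lemma 6.1 apply. Also $A^k=\varepsilon^{-1}e^{it\Lambda}a+O(\varepsilon)$ in $L^2$, because
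$$|Z|-1=\operatorname{Re}(\bar z\zeta)+O(\varepsilon^2),\qquad (u\cdot\mathbf n)\circ Z=Hp+O(\varepsilon^2)\quad\text{on }\mathbb T.$$
Therefore
$$
\|\varepsilon^{-2}\tilde\omega(t)-\varpi(\tau)\|_3+|\varepsilon^{-1}e^{it\Lambda}a(t)-A(\tau)|_0\le C(\bar K,T)\,\varepsilon.\tag{7.2}
$$
The same differences are bounded by $C(\bar K)$ in $H^m\times H^{m+1}$. By interpolation, their norms in $H^{m-1}\times H^{m+1/2}$ add up to at most $1$ when $\varepsilon$ is small.

Now (7.1) gives $L\le C_1(M_1+2)$, and Proposition 4.1 gives $K\le\bar K/2$ on $[0,t_*]$. By continuity, $K\le\bar K/2$ on the whole part of $[0,T\varepsilon^{-2}]$ on which the smooth solution exists.

**Continuation.** For an integer $m'>m$, let $K'=|\rho|_{m'}+|p|_{m'-1/2}+\|\tilde\omega\|_{m'}$. Assume inductively that the corresponding norm at level $m'-1$ is bounded. Product estimates then give $\langle X\rangle_{m'}+\|\mathbf v\|_{m'}\le CK'$.

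Define $w$ with $m'$ in place of $m$. Inverting the triangular definitions (3.3) modulo lower norms gives $K'\le C(1+|w|_0+\|\tilde\omega\|_{m'})$. Lemma 3.1 and (4.5) require no smallness, and they give
$$\frac d{dt}\big(|w|_0^2+\|\tilde\omega\|_{m'}^2\big)\le CK'^2.$$
Hence all Sobolev norms remain bounded. If the maximal time were at most $T\varepsilon^{-2}$, the solution would converge there to smooth data with $Z$ close to the identity. The local theory would then extend it. So the solution exists on $[0,T\varepsilon^{-2}]$, and (7.2) gives the first two error bounds of the theorem.

**Trajectories.** Apply Lemma 5.2 to the two components of the inverse flow $\sigma$ of $\mathbf v$, for which $\sigma(0,y)=y$. The inverse of $\chi$ has the same initial value and is transported by $v[\varpi]+u_S[A]$. By (7.2) and the $H^3$ transport estimate,
$$\|\sigma(t)-\chi^{-1}(\tau)\|_{L^\infty}=O(\varepsilon).$$
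The map $\chi(\tau,\cdot)$ is uniformly Lipschitz, so the flow of $\mathbf v$ is within $O(\varepsilon)$ of $\chi$. The particle trajectories are the images under $Z$ of the trajectories of $\mathbf v$, and $Z-z=O(\varepsilon)$. This gives the last bound. ∎

Corollary 3 is Theorem 1(b) in the rescaled units, since $T$ is arbitrary.

*Proof of Corollary 2.* We return to the original units. By (5.6),
$$\mathcal W_k(0)=k^{1/2}\Big(\pi\sum(n^2-1)|A_n^k(0)|^2+O(k^{-1/4})\Big).$$

(1) The hypothesis gives $A^k(0)\to0$ in $L^2$. By interpolation, the initial vorticities converge in $H^3$. For $A=0$, the averaged system is the Euler equation in $\mathbb D$. Theorem 1 and Lemma 6.1 give the claim.

(2) The total energy $\mathcal W_k+\frac12\int_{\Omega_t}|\nabla\psi|^2$ is conserved. By part 1, its second term converges uniformly on $[0,T]$ to the Euler energy, which is constant in time. So $\mathcal W_k(t)\to0$ uniformly. By the isoperimetric inequality, $\nabla\phi\to0$ in $L^2$. The rotational part of the velocity converges by part 1.

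(3) For $\delta>0$ take
$$
Z=\frac{z+\delta k^{-1/4}z^4}{\sqrt{1+4\delta^2k^{-1/2}}},\qquad\phi\circ Z=\tfrac13\delta\lambda_3k^{1/4}\operatorname{Im}z^3,\qquad\omega\circ Z=x_1
$$
at time zero. The area is $\pi$. The centre of mass and $\int\nabla\phi$ vanish by threefold symmetry, and $\int\nabla^\perp\psi=0$. Thus (1.2) holds, and $\mathcal N_k(0)$ is bounded.

The amplitudes converge to the single mode $A_3=\delta$, and $\mathcal W_k(0)\sim8\pi\delta^2k^{1/2}$. No exceptional quartet has three entries equal to $3$, because $|n_4|$ is strictly the largest entry and $\lambda_9\neq3\lambda_3$. So the limit is (1.3) with the steady drift
$$u_S=4\sqrt6\,\delta^2|x|^2x^\perp .$$
Since $u_S\cdot\nabla x_1\not\equiv0$, the limiting vorticity and flow have different time derivatives at $t=0$ from those of the Euler solution. Choosing $8\pi\delta^2<c$ completes the proof. ∎
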